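# Steiner systems and complete resolutions exist in polar and projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a prime power $q$ and integers $k>t\ge1$. We prove that in every finite classical polar space over $\mathbb F_q$ of sufficiently large rank $n$, a $t$-$(n,k,\lambda)$ design exists whenever the obvious necessary conditions hold. In particular, polar spaces of every type contain Steiner systems of every strength. More strongly, the set of all $k$-spaces can be partitioned into $(k-1)$-designs, each of these into $(k-2)$-designs, and so on, always with the smallest admissible index. The theorem also holds in projective spaces. There it answers a question of Keevash, Sah and Sawhney, and shows that for large $n$ divisible by $k$ the $k$-subspaces of $\mathbb F_q^n$ can be partitioned into spreads.

## 1. Introduction

A *geometry of rank $n$* over $\mathbb F_q$ is either the projective geometry of all subspaces of $V=\mathbb F_q^n$, or one of the six finite classical polar spaces of rank $n$, with ambient space $V$. We call its members *singular subspaces*. Let $\mathcal P_j$ be the set of those of vector dimension $j$.

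Write ${a\brack b}$ for the Gaussian coefficient and $[a]={a\brack 1}$. A singular $i$-space lies in
$$N(i,j)={n-i\brack j-i}\prod_{a=0}^{j-i-1}(q^{n-i-a+e}+1)$$
singular $j$-spaces. Here $e\in\{0,\pm\frac12,\pm1\}$ is the parameter of the polar space, and the product is omitted in the projective case.

A *$t$-$(n,k,\lambda)$ design* is a set of *blocks* from $\mathcal P_k$ such that every member of $\mathcal P_t$ lies in exactly $\lambda$ blocks. It is a *Steiner system* if $\lambda=1$, and a *spread* if also $t=1$. The index $\lambda$ of a design must be *admissible*:
$${k-i\brack t-i}\ \Big|\ \lambda N(i,t)\qquad(0\le i\le t).$$
The admissible indices are the multiples of a least positive one, $\lambda_t$, which is bounded in terms of $q$ and $k$.

### Previous results

In polar spaces, Weiß [W] proved that nontrivial $t$-designs exist when $k>21t/2$ and $n$ is large. Her method needs $\lambda$ exponentially large in $n$, and she noted that it was unknown whether the methods that reach $\lambda=1$ apply to polar spaces. Kiermaier, Schmidt and Wassermann [KSW] found many small 2-designs with $\lambda>1$.

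For Steiner systems with $t\ge2$, the general results are nonexistence theorems for $k\in\{n-1,n\}$ [SW, XFY]. Xu, Feng and Yu [XFY] ask which parameters with $2\le t<k<n-1$ occur. To my knowledge, no Steiner system with $2\le t<k<n$ was known in any polar space.

In projective spaces, Keevash, Sah and Sawhney [KSS] proved that admissibility suffices for fixed $q,k,t,\lambda$ and large $n$. They asked whether resolvable Steiner systems exist. More generally, they asked whether $\mathcal P_k$ can be partitioned into Steiner systems of strength $k-1$, each of these into systems of strength $k-2$, and so on.

Even partitions of $\mathcal P_k$ into spreads, called *parallelisms*, were known only in special cases. For $k=2$ they exist when $n$ is a power of 2 [Be], and when $n$ is even and $q\in\{2,3,4,8,16\}$ [Ba, XF]. Finding an infinite family with $k\ge3$ is Research Problem 90 in [E].

### New results

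**Theorem 1.** *For every prime power $q$ and every $k\ge2$ there is $n_0$ such that the following holds in every geometry of rank $n\ge n_0$ over $\mathbb F_q$. There are partitions $\Pi_k=\{\mathcal P_k\},\Pi_{k-1},\dots,\Pi_1$ of $\mathcal P_k$, each refining the previous one, such that every part of $\Pi_t$ is a $t$-$(n,k,\lambda_t)$ design.*

**Corollary 2.** *Let $n\ge n_0(q,k)$, $1\le t<k$ and $1\le\lambda\le N(t,k)$.*

1. *A $t$-$(n,k,\lambda)$ design exists if and only if $\lambda$ is admissible.*
2. *$\mathcal P_k$ can be partitioned into such designs if and only if $\lambda$ is admissible and divides $N(t,k)$.*
3. *If $n\equiv k\pmod{\operatorname{lcm}(1,\dots,k)}$, all the designs in Theorem 1 are Steiner systems.*
4. *The $k$-subspaces of $\mathbb F_q^n$ can be partitioned into spreads if and only if $k\mid n$.*

*Proof.* For 1 and 2, take unions of $\lambda/\lambda_t$ parts of $\Pi_t$. For 3, each factor of
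$${n-i\brack t-i}\Big/{k-i\brack t-i}=\prod_{j=i}^{t-1}\frac{q^{n-j}-1}{q^{k-j}-1}$$
is an integer. For 4, we have $\lambda_1=1$ exactly when $k\mid n$. ∎

We do not compute $n_0$, and the theorem says nothing about $k$ close to $n$.

### Method

The overall scheme of reserve, absorber, regularity boost, nibble and cover follows Delcourt and Postle [DP] and Keevash [K]. Gluing exchanges, using rainbow configurations, and generating a lattice modulo a constant are ideas from [KSS, K]. Four further ingredients drive the proof:

- an integral solution obtained from Schubert cells (Section 3);
- an exchange that treats all strengths at once (Section 5);
- a sparse generating set supported on subgeometries of codimension about $2\sqrt n$, which reduces the extension problems to linear algebra (Section 7);
- a one-step passage from signed decompositions to an absorber (Section 8).

No earlier existence theorem for designs is used.

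## 2. Preliminaries

Throughout, $q$ and $k$ are fixed and $n\to\infty$. All implied constants ultimately depend only on $q$ and $k$. Put $\nu=|V|$. Then $\log\nu=\Theta(n)$, and $N(i,j)=\Theta(\nu^{j-i})$ for bounded $j$. We identify sets and multisets with their multiplicity vectors, and $\|\cdot\|$ is the maximum norm.

### Forms

A parabolic polar space in characteristic 2 is isomorphic to a symplectic one, so we omit that case. Thus in the polar case $V$ carries a nondegenerate form $\langle\,,\rangle$, linear in its first argument. Let $\kappa(x)$ be the quadratic form in the orthogonal cases and $\langle x,x\rangle$ otherwise. In the projective case, set $\langle\,,\rangle=0$ and $\kappa=0$.

Call $x$ *singular* if $\kappa(x)=0$. Pairwise perpendicular singular vectors span a singular subspace. By Witt's theorem, the isometry group is transitive on each $\mathcal P_j$, and on the nonzero vectors with any given value of $\kappa$.

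**Lemma 3.** *On an affine subspace of $V$ of codimension less than $n/2$, each value in $\kappa(V)$ is taken by a proportion at least $q^{-2}$ of the vectors.*

*Proof.* We may assume that $\kappa\ne0$. Let $W$ be the direction of the affine subspace. Take two singular $n$-spaces that are perfectly paired by the form. Each meets $W$ in dimension greater than $n/2$, so $W$ contains singular $x,y$ with $\langle x,y\rangle=1$. Every coset of $\operatorname{span}(x,y)$ contains a vector $v\perp x,y$. Now $\kappa(v+ax+y)$ equals $\kappa(v)+a$ in the orthogonal case and $\kappa(v)+a+\bar a$ in the Hermitian case. It therefore takes every value. ∎

### Quoted results

Besides textbook facts, we use the following two results.

**(Q1)** (Kantor [Ka]; see also [W, §4].) For $t\le k$, the inclusion matrix of $t$-subspaces against $k$-subspaces of $\mathbb F_q^{k+t}$ is nonsingular over $\mathbb Q$.

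**(Q2)** (Ehard, Glock and Joos [EGJ, Theorem 1.2], with $\delta=1/2$.) Let $r\ge2$, let $\varepsilon=1/(100r^2)$, and let $\Delta$ be large. Consider an $r$-uniform hypergraph with edge set $E$, degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and $|E|\le\exp(\Delta^{\varepsilon^2})$. Suppose we are given at most $\exp(\Delta^{\varepsilon^2})$ functions $\omega:E\to\mathbb R_{\ge0}$, each with $\omega(E)\ge\Delta^{3/2}\|\omega\|$. Then some matching $\mathcal M$ satisfies $\omega(\mathcal M)=(1\pm\Delta^{-\varepsilon})\omega(E)/\Delta$ for all of them.

### Cells and tiles

Put $b_t=\lambda_t|\mathcal P_t|/{k\brack t}$. Double counting gives
$$\lambda_tN(i,t)\Big/{k-i\brack t-i}=b_t{k\brack i}\Big/|\mathcal P_i|.$$
So $b_t$ generates the group of integers $b$ for which $b{k\brack i}/|\mathcal P_i|$ is an integer for all $i\le t$. Hence $m_t=b_{t+1}/b_t$ is an integer. Also $m_t=\Theta(\nu)$, $\lambda_k=1$ and $b_k=|\mathcal P_k|$.

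Form a rooted tree with its root at level $k$ and its leaves at level 1. Each node at level $t+1$ has $m_t$ children, labelled $1,\dots,m_t$. There are $b_k/b_t$ nodes at level $t$. Write $|v|$ for the level of $v$. Every node counts as its own ancestor.

A *pair* $(S,v)$ consists of a singular subspace and a node. Write $(S,v)\preceq(T,w)$ if $S\le T$ and $v$ is an ancestor of $w$. The *gap* of $(S,v)$ is $|v|-\dim S$.

- A *cell* is a pair of gap 0. Its level is that of its node.
- A *tile* is a pair $Q=(B,\ell)$ with $B\in\mathcal P_k$ and $\ell$ a leaf. We regard it as the set of cells $\xi\preceq Q$. It has $r=\sum_{t=1}^k{k\brack t}$ cells.
- For a pair $(S,v)$ of positive gap, its *star* is the set of cells $\xi\succeq(S,v)$.

For a weighting $\Phi$ of the tiles, put $\partial\Phi(\xi)=\sum_{Q\ni\xi}\Phi(Q)$. Let $\Lambda$ and $\Lambda_{\mathbb R}$ be the images under $\partial$ of the integer and real weightings. Let $\tau(\xi)=\lambda_t$ for cells $\xi$ of level $t$.

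**It suffices to find a nonnegative integer weighting $\Phi$ with $\partial\Phi=\tau$.** Indeed, the equations at level $k$ say that every block is assigned exactly one leaf. Those at level $t$ say that the blocks assigned below any level-$t$ node form a $t$-$(n,k,\lambda_t)$ design.

The following counts are immediate.

- Every cell lies in $\Theta(\nu^{k-1})$ tiles. Two distinct cells lie in $O(\nu^{k-2})$ common tiles.
- The star of a pair of gap $g$ has $\Theta(\nu^g)$ cells. Every cell lies in $O(1)$ stars, and there are $\nu^{O(1)}$ stars.
- The constant weighting $b_1/b_k=\Theta(\nu^{1-k})$ has boundary $\tau$, since $N(t,k)b_t/b_k=\lambda_t$.

A multiset $J$ of cells is *$\theta$-bounded* if $\sum_{\xi\in\Sigma}J(\xi)\le\theta|\Sigma|$ for every star $\Sigma$. Put
$$d=2\lfloor\sqrt n\rfloor,\qquad z=q^d.$$
Thus $z=\nu^{o(1)}$, while $z$ exceeds every fixed power of $n$. Call $J$ *thin* if $\|J\|\le n^{O(1)}$ and $J$ is $(n^{O(1)}/z)$-bounded. A set $X$ of tiles is thin if $\partial X$ is thin. A multiset supported on a thin set, with multiplicities at most $n^{O(1)}$, is thin.

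## 3. An integral solution

We begin with a weighted form of the classical induction for signed designs (compare [GJ, Wi]).

Take a finite totally ordered set, partitioned into nonempty classes. A *face* is a subset meeting each class at most once. On $\mathbb Z[1/q]$-combinations of faces, define
$$\delta_i\sigma=\sum_{\rho\subseteq\sigma,\ |\rho|=i}q^{\operatorname{inv}(\rho,\sigma)}\rho,\qquad \operatorname{inv}(\rho,\sigma)=\#\{(a,b)\in(\sigma\setminus\rho)\times\rho:a<b\}.$$
For $y\in\sigma\setminus\rho$ we have
$$\operatorname{inv}(\rho\cup y,\sigma)+\operatorname{inv}(\rho,\rho\cup y)=\operatorname{inv}(\rho,\sigma)+\#\{a\in\sigma\setminus\rho:a<y\}.$$
Consequently $\delta_{i-1}\delta_i\sigma=[|\sigma|-i+1]\,\delta_{i-1}\sigma$. If $x$ is smaller than all elements of $\sigma$ and $x\sigma=\{x\}\cup\sigma$ is a face, then
$$\delta_i(x\sigma)=x\,\delta_{i-1}\sigma+q^i\delta_i\sigma.\tag{1}$$

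Let $J_i$ be a combination of faces of size $i$. Call $(J_0,\dots,J_t)$ *$k$-consistent* if $\delta_{i-1}J_i=[k-i+1]J_{i-1}$ for $1\le i\le t$.

**Lemma 4.** *Let $0\le t\le k$, and suppose there are at least $k+t$ classes. For every $k$-consistent sequence there is a combination $\Phi$ of faces of size $k$ with $\delta_i\Phi=J_i$ for all $i\le t$.*

*Proof.* We induct on the number of elements, for all $k,t$ simultaneously. If $t=0$, take a multiple of any face of size $k$. If $t=k$, take $\Phi=J_k$.

Otherwise let $x$ be the least element. Write $J_i=A_i+xC_{i-1}$, where $A_i$ and $C_{i-1}$ avoid $x$ and $C_{-1}=0$. By (1), the sequence $(C_0,\dots,C_{t-1})$ is $(k-1)$-consistent, and
$$\delta_{i-1}A_i=[k-i+1]A_{i-1}-q^{i-1}C_{i-1}.\tag{2}$$

Suppose $x$ is not alone in its class. Delete that class and use induction to find $\Phi_1$, on faces of size $k-1$, with $\delta_i\Phi_1=C_i$ for $i<t$. The sequence $J_i-\delta_i(x\Phi_1)$ is $k$-consistent and avoids $x$. Deleting only $x$ preserves the number of classes, so induction finishes this case.

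Suppose $x$ is alone in its class. By (2) and $1+q[k-i]=[k-i+1]$, the sequence $(A_i-q^iC_i)_{i<t}$ is $k$-consistent. Induction with $(k,t-1)$ gives $\Phi_0$ avoiding $x$ with $\delta_i\Phi_0=A_i-q^iC_i$ for $i<t$. Put $C_t=q^{-t}(A_t-\delta_t\Phi_0)$. By (2),
$$\delta_{t-1}C_t=q^{-1}([k-t+1]-1)C_{t-1}=[k-t]C_{t-1}.$$
Induction with $(k-1,t)$ gives $\Phi_1$ avoiding $x$ with $\delta_i\Phi_1=C_i$ for $i\le t$. By (1), $\Phi=\Phi_0+x\Phi_1$ works. ∎

For a function $\Phi$ on $\mathcal P_j$ and $i\le j$, define its shadow on $\mathcal P_i$ by $\operatorname{sh}_i\Phi(S)=\sum_{B\ge S}\Phi(B)$.

**Proposition 5.** *For each $t<k$ there is $\Phi\in\mathbb Z^{\mathcal P_k}$ with $\operatorname{sh}_t\Phi\equiv\lambda_t$. Moreover, $\tau\in\Lambda$.*

*Proof.* Fix a maximal singular flag $0=V_0<\dots<V_n$. In the projective case, order its $n$ steps and let each form a class. In the polar case, continue the flag with $V_n^\perp<\dots<V_0^\perp$, and order the $2n$ one-dimensional steps $V_a/V_{a-1}$ and $V_{a-1}^\perp/V_a^\perp$ along it. The two steps with the same $a$ form a class. Every singular vector of $V_n^\perp$ lies in $V_n$.

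The *type* of a singular subspace is the set of steps at which its intersection with the flag grows. By the Bruhat decomposition, the types are exactly the faces, and the subspaces of each type form one orbit of the unipotent radical of a Borel subgroup. This is a $p$-group, where $p$ is the characteristic. So the uniform probability distribution $u_\sigma$ on the subspaces of type $\sigma$ has values in $\mathbb Z[1/q]$.

Counting echelon forms shows that a subspace of type $\sigma$ has $q^{\operatorname{inv}(\rho,\sigma)}$ subspaces of each type $\rho\subseteq\sigma$, and none of other types. Since shadows commute with the group action,
$$\operatorname{sh}_iu_\sigma=\sum_{\rho\subseteq\sigma,\ |\rho|=i}q^{\operatorname{inv}(\rho,\sigma)}u_\rho.$$
Thus $\sigma\mapsto u_\sigma$ identifies $\delta_i$ with $\operatorname{sh}_i$.

For $i\le t$, let $J_i$ be the constant integer function $b_t{k\brack i}/|\mathcal P_i|$ on $\mathcal P_i$. It is an integer combination of the $u_\rho$, and double counting gives $\operatorname{sh}_{i-1}J_i=[k-i+1]J_{i-1}$. By Lemma 4, some constant $p^a\lambda_t$ is the $t$-shadow of an integer vector. The constant $N(t,k)$ is also such a shadow, and it is coprime to $p$. An integer combination of the two gives $\lambda_t$.

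For the second assertion, we assign to every node $v$ an integer vector $\Phi_v$ with $\operatorname{sh}_{|v|}\Phi_v\equiv\lambda_{|v|}$. The root gets the all-ones vector. If $|v|=t+1$, then $\operatorname{sh}_t\Phi_v\equiv m_t\lambda_t$. Give $m_t-1$ children of $v$ the vector $\Phi$ just constructed, and give the last child $\Phi_v-(m_t-1)\Phi$. The weighting $(B,\ell)\mapsto\Phi_\ell(B)$ has boundary $\tau$. ∎

## 4. Random realisations

A *base* consists of a subspace $F\le V$ of dimension $O(1)$, not necessarily singular, and a nonempty ancestor-closed set of $O(1)$ *old* nodes. The base *spanned* by some pairs consists of the sum of their subspaces and the ancestors of their nodes.

An *extension* of a base adjoins $h=O(1)$ abstract basis vectors $e_1,\dots,e_h$ to $F$. It also enlarges the old tree by $O(1)$ abstract *new* nodes at levels at least 1.

A *formal pair* $(W,w)$ consists of a subspace $W\le F\oplus\mathbb F_q^h$ whose projection to $F$ is singular, and a node of the enlarged tree. Formal cells, formal tiles and $\partial$ are defined as before. The *trace* of $(W,w)$ is the actual pair $(W\cap F,v)$, where $v$ is the lowest old ancestor of $w$. A formal cell is *old* if it equals its trace, and *new* otherwise. The trace of a new cell has positive gap.

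A *realisation* $\phi$ consists of:

- an injective linear map $F\oplus\mathbb F_q^h\to V$ fixing $F$ pointwise, such that $Z=\phi(\mathbb F_q^h)$ is singular and perpendicular to $F$;
- an injective parent-preserving map from the enlarged tree to the actual tree, fixing the old nodes.

It sends formal cells and tiles injectively to cells and tiles. A *random realisation* is a uniformly chosen one.

**Lemma 6.** *Let $(W,w)$ have trace $(S,v)$. A random realisation sends it to any given pair with probability*
$$O\big(\nu^{-(\dim W-\dim S)-(|v|-|w|)}\big).$$
*In particular, the image of a new cell lies in the star $\Sigma$ of its trace and takes each value with probability $O(1/|\Sigma|)$. It lies in any given $\theta$-bounded set with probability $O(\theta)$.*

*Proof.* Choose the vectors $\phi(e_a)\in V$ and the labels of the new nodes independently and uniformly. Applying Lemma 3 successively to $\phi(e_1),\dots,\phi(e_h)$ shows that the outcome is a realisation with probability $\Omega(1)$. So it suffices to prove the bound for these independent choices.

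A basis of $W$ modulo $S$ then has independent uniform images in $V$, and each must fall in a given subspace of bounded size. In addition, $|v|-|w|$ independent labels must take prescribed values. ∎

For a cell $\xi=(T,v)$, the *generic tile* $G_\xi$ is the formal tile obtained by adding $k-\dim T$ new vectors to $T$ and a new path from $v$ down to level 1. Over the base spanned by $\xi$, its random image is a uniformly random tile through $\xi$. All its cells other than $\xi$ are new, and their traces are $\preceq\xi$.

A *task* consists of:

- $O(1)$ actual cells, called its *anchors*;
- an extension of a base, with a list of $O(1)$ new cells, each having trace $\preceq$ some anchor;
- a required event for the realisation, which is the sure event unless one is specified.

**Lemma 7 (packing).** *Let $\beta\ge1$, $\theta\ge\nu^{-1/2}$ and $\beta^2\theta=o(1)$. Consider tasks whose required events have probability at least $1/\beta$ and whose anchors together form a $\theta$-bounded multiset. Let $D$ be a $\theta$-bounded set.*

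*Then we can realise every task within its required event so that the images of all the listed cells are distinct, avoid $D$, and form an $O(\beta\theta)$-bounded set.*

*Proof.* For each task, let $\Gamma$ be the set of images of its listed cells under a random realisation conditioned on the required event. At most $\theta|\Sigma|$ tasks have an anchor in a given star $\Sigma$, and every cell lies in $O(1)$ stars. So Lemma 6 gives a constant $C\ge1$ with
$$\sum_{\text{tasks}}\Pr(\xi\in\Gamma)\le C\beta\theta\quad\text{for every cell }\xi.$$

Process the tasks in order, conditioning each $\Gamma$ further on avoiding $D$ and all earlier choices. Stop if the union of the choices ceases to be $4C\beta\theta$-bounded. Until then, the further conditioning is on an event of probability $1-O(\beta^2\theta)\ge1/2$.

Fix a star $\Sigma$, and let $Y$ count the chosen cells in it when the process ends. The increments of $Y$ are at most a constant $c$. Their conditional means sum to at most $y=2C\beta\theta|\Sigma|=\Omega(\nu^{1/2})$. Since $\exp(x)\le1+1.8x$ on $[0,1]$, we get $\mathbb E\exp(Y/c)\le\exp(1.8y/c)$. Hence $\Pr(Y>2y)\le\exp(-0.2y/c)$. By a union bound over stars, with high probability the stopping condition is never met. ∎

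In particular, when $\beta=1$, thin anchors and a thin set $D$ give a thin set of images.

## 5. Exchanges and flowers

Tiles and cells make sense over any vector space and any tree with levels $k,\dots,1$. The next construction uses nested Delsarte–Gabidulin codes.

**Lemma 8 (exchange).** *Over a $2k$-dimensional space and the complete $q^k$-ary tree with levels $k,\dots,1$, there are families $\Upsilon^+,\Upsilon^-$ of tiles that partition the same nonempty set $\Omega$ of cells. Any tile of $\Upsilon^+$ shares at most one cell with any tile of $\Upsilon^-$.*

*Proof.* Let $\mathbb K=\mathbb F_{q^k}$, and use the space $\mathbb K\oplus\mathbb K$. The nodes at level $t$ are the tuples $(a_k,\dots,a_{t+1})$ over $\mathbb K$, and ancestors are initial segments. For $a\in\mathbb K^k$, put $f_a(x)=\sum_{i=1}^ka_ix^{q^i}$ and $\ell_a=(a_k,\dots,a_2)$. Define
$$\Upsilon^+=\{(\operatorname{graph}f_a,\ \ell_a):a\in\mathbb K^k\},\qquad \Upsilon^-=\{(\operatorname{graph}(f_a+\mathrm{id}),\ \ell_a):a\in\mathbb K^k\}.$$

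A nonzero polynomial $\sum_{i=1}^ta_ix^{q^i}$ has at most $q^{t-1}$ distinct roots. By counting, these polynomials therefore restrict bijectively to the $\mathbb F_q$-linear maps from any given $t$-subspace of $\mathbb K$ to $\mathbb K$. So each family partitions the set of cells whose subspace meets $0\oplus\mathbb K$ trivially.

Take tiles of $\Upsilon^+$ and $\Upsilon^-$ indexed by $a$ and $a'$. Let the lowest common ancestor of their leaves have level $t$. Then $a_i=a_i'$ for $i>t$, so $x+f_{a'-a}(x)$ is a nonzero polynomial of degree at most $q^t$. The blocks thus meet in dimension at most $t$. A common cell has level at least $t$, so there is at most one. ∎

Two tiles share exactly one cell, of level $t$, precisely when their blocks meet in dimension $t$ and the lowest common ancestor of their leaves has level $t$. In the space and tree of Lemma 8, all such ordered pairs of tiles are equivalent under linear maps and tree automorphisms. For each $t$, such a pair occurs in $\Upsilon^+\times\Upsilon^-$.

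Given formal tiles $Q',Q''$ sharing exactly one cell, we can therefore build a *fresh exchange on $(Q',Q'')$*. Complete the sum of their blocks to a $2k$-space with previously unused basis vectors. Complete their two paths to a $q^k$-ary tree with previously unused nodes. Then place the exchange there with $Q'\in\Upsilon^+$ and $Q''\in\Upsilon^-$. A *fresh exchange on $Q'$* is defined likewise, requiring only $Q'\in\Upsilon^+$.

A *flower* consists of a tile $Q=(B,\ell)$ and, for each $\xi\in Q$, a tile $P_\xi=(B_\xi,\ell_\xi)$ containing $\xi$, called a *petal*. We assume no disjointness or perpendicularity between petals.

**Lemma 9 (flower).** *Over the base spanned by a flower there are families $\mathcal T^+,\mathcal T^-$ of $O(1)$ formal tiles such that:*

1. *$\partial\mathcal T^+=\partial\mathcal T^-+\sum_{\xi\in Q}(\partial P_\xi-\xi)$.*
2. *The tiles of $\mathcal T^-$ are pairwise disjoint and have only new cells.*
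3. *Each tile of $\mathcal T^\pm$ has trace $\preceq Q$ or $\preceq$ some petal. If it has an old cell, then for some $\xi$ its block lies in $B_\xi\oplus\mathbb F_q^h$ and all its old cells lie in $P_\xi\setminus\{\xi\}$.*

*Proof.* Take a fresh exchange $\Omega_0$ on $Q$. For $\xi\in Q$, let $Q_\xi$ be its negative tile containing $\xi$. These tiles are distinct, and $Q_\xi$ has trace $\xi$.

For each $\xi$, take a generic tile $G_\xi$ using fresh vectors and nodes. It shares exactly $\xi$ with each of $Q_\xi$ and $P_\xi$. Take fresh exchanges $\Omega_\xi$ on $(Q_\xi,G_\xi)$ and $\Omega'_\xi$ on $(G_\xi,P_\xi)$. The space of each exchange projects into $B$ or some $B_\xi$, so its tiles are indeed formal tiles.

Let $\mathcal T^\pm$ consist of the positive and negative tiles of all these exchanges, omitting the designated tiles $Q,Q_\xi,G_\xi,P_\xi$. Summing the identities $\partial\Upsilon^+=\partial\Upsilon^-$ cancels each $Q_\xi$ and $G_\xi$. This gives assertion 1.

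Call a cell *$\xi$-private* if it involves a vector coordinate or a node introduced for $G_\xi$, $\Omega_\xi$ or $\Omega'_\xi$. Such cells occur in no exchanges other than $\Omega_\xi$ and $\Omega'_\xi$. Every cell of $\Omega_\xi\setminus Q_\xi$ and of $\Omega'_\xi\setminus P_\xi$ is $\xi$-private.

Because $Q_\xi$ has trace $\xi$, the spaces of $\Omega_\xi$ and $\Omega'_\xi$ meet exactly in the block of $G_\xi$, and their trees meet exactly in its path. Hence $\Omega_\xi\cap\Omega'_\xi=G_\xi$. It follows that the sets
$$\Omega_0\setminus\bigcup_\xi Q_\xi,\qquad \Omega_\xi\setminus G_\xi,\qquad \Omega'_\xi\setminus P_\xi\qquad(\xi\in Q)$$
are pairwise disjoint. The old cells of $\Omega_0$, $\Omega_\xi$ and $\Omega'_\xi$ are $Q$, $\{\xi\}$ and $P_\xi$ respectively, so the displayed sets contain no old cell. The family $\mathcal T^-$ partitions their union. This proves assertion 2.

The retained tiles of $\Omega_0$ and $\Omega_\xi$ have no old cells, and their traces are $\preceq Q$. The retained tiles of $\Omega'_\xi$ have traces $\preceq P_\xi$ and blocks in $B_\xi\oplus\mathbb F_q^h$. They avoid $\xi$, since $G_\xi$ and $P_\xi$ cover it in the two partitions. This proves assertion 3. ∎

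## 6. Decoding

For $t<k$, a *sibling class* at level $t$ consists of the cells $(T,w)$, where $T$ is fixed and $w$ ranges over the children of a fixed node $v$. Every $J\in\Lambda_{\mathbb R}$ satisfies
$$[k-t]\sum_{w\text{ child of }v}J(T,w)=\sum_{T'\in\mathcal P_{t+1},\ T'>T}J(T',v),$$
as one checks on a single tile. Consequently:

> $(*)$ If $J\in\Lambda_{\mathbb R}$ vanishes above level $t<k$, it sums to zero on every sibling class at level $t$.

Let $\xi=(T,w)$ and $\xi'=(T,w')$ be distinct siblings at level $t$. Extend the base they span by $k$ new vectors, and by new paths from $w,w'$ to leaves $\ell,\ell'$.

By (Q1), there are bounded integers $a_B$, indexed by the $k$-subspaces of $T\oplus\mathbb F_q^k$, whose $t$-shadow is $N_0$ at $T$ and zero elsewhere. Here $N_0\ge2$ is a constant, chosen to work for all $t<k$. The *decoder* for $(\xi,\xi')$ is
$$\sum_Ba_B\big((B,\ell)-(B,\ell')\big).$$
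Its boundary vanishes above level $t$ and equals $N_0(\xi-\xi')$ at level $t$. The only old cells in its tiles are $\xi$ and $\xi'$. Every other cell has trace $\preceq\xi$ or $\preceq\xi'$. Put $N_1=N_0^{k-1}$.

**Lemma 10.** *For every thin set $K$ of cells there is a thin set $X$ of tiles with the following property. For each integer vector $J\in\Lambda_{\mathbb R}$ supported on $K$, there is $\Phi\in\mathbb Z^X$ with $\partial\Phi=N_1J$ and $\|\Phi\|\le n^{O(1)}\|J\|$.*

*Proof.* We first claim that every nonempty finite set $\mathcal S$ carries a graph of maximum degree at most $1+\log_2|\mathcal S|$ with this property: each integer vector $f$ of sum zero is an integer combination of differences $\xi-\xi'$ along edges, with coefficients at most $2\|f\|$ in absolute value.

To see this, place a largest possible hypercube in $\mathcal S$, and attach the other vertices to it by a matching. Move their entries into the cube. Every cut of a hypercube has at least as many edges as its smaller side has vertices. The integral max-flow min-cut theorem now gives the claim.

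Use Lemma 7 to realise a generic tile through each level-$k$ cell of $K$. Put these tiles in $X$, and add their cells to $K$. Then, for $t=k-1,\dots,1$, do the following. Place the above graph on the intersection of the current $K$ with each level-$t$ sibling class. Use Lemma 7 to realise a decoder for each edge. Add the tiles to $X$ and their cells to $K$. The graph degrees are $O(n)$, so the anchors, $X$ and $K$ remain thin. None of these choices depends on $J$.

Given $J$, subtract multiples of the boundaries of the generic tiles to clear level $k$. At each lower level in turn, multiply the remaining vector by $N_0$, and clear that level using $(*)$ and the decoders. Each of the $k$ steps increases the relevant norms by a factor at most $n^{O(1)}$. At the end we have expressed $N_1J$ as required. ∎

**Lemma 11.** *Let $D\in\Lambda$ be an $o(1)$-bounded set of cells, and put $\mu=\tau-D$. Then $\mu=\partial\Phi$ for some real $\Phi\ge0$ with $\|\Phi\|=O(\nu^{1-k})$.*

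*Proof.* Let $D_0=\{\xi:\mu(\xi)=0\}\subseteq D$. Call a tile *available* if it avoids $D_0$.

We claim that each $J\in\Lambda_{\mathbb R}$ vanishing on $D_0$ is the boundary of a real weighting of available tiles with norm $O(\nu^{1-k}\|J\|)$. Again we clear the levels from the top. A weighting of this size changes $J$ by $O(\|J\|)$, so it suffices to clear the highest remaining level $t$.

If $t=k$, spread each $J(\xi)$ uniformly over the available tiles through $\xi$. By Lemma 6 there are $\Theta(\nu^{k-1})$ of them when $\xi\notin D_0$.

Suppose $t<k$, and let $\mathcal S$ be a sibling class at level $t$ with $D_0$ removed. The class lies in the star of a pair of gap 1, so $|\mathcal S|=\Theta(\nu)$. By $(*)$,
$$J|_{\mathcal S}=\sum_{\xi\ne\xi'\in\mathcal S}\frac{J(\xi)}{|\mathcal S|}(\xi-\xi').$$
Replace each $\xi-\xi'$ by $N_0^{-1}$ times the average of its decoder over the realisations avoiding $D_0$. These are a proportion $1-o(1)$ of all realisations.

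Fix a tile $(B,\ell)$. A decoder for $((T,w),(T,w'))$ can use it only if $w$ or $w'$ is an ancestor of $\ell$. This leaves $O(\nu)$ choices of $(w,w')$. There are $O(\nu^{t-s})$ choices of $T$ with $\dim(T\cap B)=s$. By Lemma 6, each such decoder uses the tile with probability $O(\nu^{-(k-s)-(t-1)})$. Its coefficient is $O(\|J\|/\nu)$. Multiplying and summing over $s$ gives $O(\nu^{1-k}\|J\|)$, which proves the claim.

Now put
$$\Phi_0(Q)=\frac{b_1}{b_k}\prod_{\xi\in Q}\frac{\mu(\xi)}{\tau(\xi)}.$$
This is $\Theta(\nu^{1-k})$ on available tiles and zero on the others. By Lemma 6, the other cells of a random tile through $\xi$ avoid $D$ with probability $1-o(1)$. Hence $\partial\Phi_0(\xi)=(1-o(1))\mu(\xi)$, uniformly in $\xi$. Apply the claim to $\mu-\partial\Phi_0$. The correction has norm $o(\nu^{1-k})$, so adding it to $\Phi_0$ preserves nonnegativity. ∎

## 7. A sparse generating set

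### Patches

Fix a subspace $U$ of codimension $d$. In the polar case, take it to be the orthogonal complement of $d/2$ mutually perpendicular hyperbolic planes. Thus $U$ carries a geometry of the same type, and $|U|=\nu/z$.

For each *index* $i\in\{1,\dots,n^2z^{k-1}\}$, make the following independent choices. Let $U_i$ be the image of $U$ under a uniformly random isometry. For each $1\le t<k$, let $C_{i,t}\subseteq\{1,\dots,m_t\}$ contain each label with probability $1/z$.

A pair $(S,v)$ is *inside $i$* if $S\le U_i$ and each non-root ancestor $w$ of $v$ has its label in $C_{i,|w|}$. Let $K_i$ be the set of cells inside $i$, and let $K=\bigcup_iK_i$. Let $Y_i\le V^*$ be the annihilator of $U_i$, and write $Y_I=\sum_{i\in I}Y_i$.

**Lemma 12.** *The choices can be made so that:*

- **(P1)** *Every pair of gap $g\ge1$ is inside $\Theta(n^2z^{g-1})$ indices. Every cell is inside at most $n^2$ indices.*
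- **(P2)** *If $1\le|I|\le\log n$, the sum $Y_I$ is direct, and $|\bigcap_{i\in I}C_{i,t}|=(1\pm\frac12)m_tz^{-|I|}$ for all $t<k$.*

*For such choices, $K$ is thin.*

*Proof.* By transitivity, a singular $s$-space lies in $U_i$ with probability $\Theta(z^{-s})$. So a pair of gap $g$ is inside $i$ with probability $\Theta(z^{g-k})$. Chernoff's inequality and a union bound over $\exp(O(n))$ pairs give (P1) with high probability.

There are only $\nu^{o(1)}$ sets $I$ in (P2), and the label estimate follows from Chernoff's inequality. By Lemma 3 and Witt's theorem, every nonzero element of $V^*$ has an orbit of size $\Omega(\nu)$. Hence $Y_i$ meets a fixed subspace of size $\nu^{o(1)}$ nontrivially with probability at most $\nu^{-1+o(1)}$. A union bound gives directness.

Finally, $K_i$ meets the star of a pair of gap $g$ only if that pair is inside $i$. It then meets the star in $O((\nu/z)^g)$ cells. By (P1), $K$ is $O(n^2/z)$-bounded. ∎

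Fix such choices. For $F\le V$, put $F^\flat=\{\langle\cdot,x\rangle:x\in F\}\le V^*$. In the projective case $F^\flat=0$. Recall that $Z$ denotes the span of the images of the new vectors.

**Lemma 13 (steering).** *Consider $O(1)$ formal pairs $\pi_j$ over a base with space $F$, and a set $I$ of $O(1)$ indices. Suppose that some of the $\pi_j$ have prescribed distinct indices $i_j\in I$, that the trace of each such $\pi_j$ is inside $i_j$, and that $F^\flat$ meets the sum of their $Y_{i_j}$ trivially. Suppose the traces of all the other $\pi_j$ have positive gap.*

*Then the other pairs can be given distinct indices $i_j$, forming a set $I'$ disjoint from $I$, such that with probability at least $\nu^{-o(1)}$ a random realisation satisfies both of the following:*

1. *$\phi(\pi_j)$ is inside $i_j$ for every $j$.*
2. *The sum of the three spaces $F^\flat+Y_I$, $Y_{I'}$ and $Z^\flat$ is direct.*

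*Proof.* Assign the missing indices one at a time. Let $I_0$ consist of $I$ and the indices assigned so far. By (P1), the next trace is inside at least $\dim F+1$ indices outside $I_0$. Take exactly that many. By (P2), their spaces $Y_i$ are independent modulo $Y_{I_0}$. So at least one of them meets $F^\flat+Y_{I_0}$ trivially, and we choose it.

At the end, $Y_{I'}\cap(F^\flat+Y_I)=0$. Moreover, $F^\flat$ and all the $Y_{i_j}$ are independent.

Let $W_j$ be the subspace of $\pi_j$. Since $W_j\cap F\le U_{i_j}$, there is a linear map $\psi_j:F\oplus\mathbb F_q^h\to V/U_{i_j}$ that is the quotient map on $F$ and vanishes on $W_j$.

Put $Y=F^\flat+Y_I+Y_{I'}$, a space of dimension $O(d)$. We choose $x_a=\phi(e_a)$ successively. Write $Z_a=\operatorname{span}(x_1,\dots,x_a)$. We require:

- $x_a+U_{i_j}=\psi_j(e_a)$ for all $j$, and $x_a\perp F+Z_{a-1}$;
- $x_a$ is singular;
- $x_a\notin F+Z_{a-1}$ and $Z_a^\flat\cap Y=0$.

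By induction, $(F+Z_{a-1})^\flat$ and the $Y_{i_j}$ are independent. The first requirement therefore defines a nonempty affine subspace of codimension $O(d)$. By Lemma 3, it contains $\nu^{1-o(1)}$ singular vectors. The last requirement excludes at most $\nu^{o(1)}$ vectors.

For every new node at level $t$, choose an unused label in $\bigcap_jC_{i_j,t}$. By (P2) there are $\nu^{1-o(1)}$ choices. All the realisations so obtained satisfy 1 and 2, and they form a proportion at least $\nu^{-o(1)}$ of all realisations. ∎

### Reduction to the patches

Let $H\le\Lambda$ be generated by the boundaries of the tiles that are inside some index. Its elements are supported on $K$.

A tile $(B,\ell)$ is *rainbow* if its cells $\xi$ can be given distinct indices $i(\xi)$ with
$$\xi\in K_{i(\xi)}\qquad\text{and}\qquad B^\flat\cap\sum_\xi Y_{i(\xi)}=0.$$
It is *rainbow off $\xi_0$* if the same holds with the cell $\xi_0$ omitted.

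**Lemma 14.**

1. *A random tile through any cell $\xi$ is rainbow off $\xi$ with probability at least $\nu^{-o(1)}$.*
2. *If $Q$ is rainbow, then $\partial Q\in H$.*
3. *For each cell $\xi$, choose any tile $P_\xi\ni\xi$ that is rainbow off $\xi$. Then $L-\sum_\xi L(\xi)\,\partial P_\xi\in H$ for every $L\in\Lambda$.*

*Proof.* For 1, apply Lemma 13 to the new cells of $G_\xi$, with $I=\varnothing$.

For 2, take a fresh exchange on $Q$ over the base spanned by $Q$. The negative tile containing $\xi\in Q$ has trace $\xi$, and we prescribe for it the index $i(\xi)$. Every remaining tile other than $Q$ shares no cell with $Q$, so its trace has positive gap. Lemma 13 gives a realisation in which each tile other than $Q$ is inside some index. The identity $\partial\Upsilon^+=\partial\Upsilon^-$ then shows that $\partial Q\in H$.

For 3, by linearity we may take $L=\partial Q$. Apply Lemma 9 to the flower with centre $Q$ and petals $P_\xi$. Let $I_\xi$ be the set of indices witnessing that $P_\xi$ is rainbow off $\xi$, and let $I=\bigcup_{\xi\in Q}I_\xi$. Apply Lemma 13 to all the new cells of the tiles in $\mathcal T^\pm$, with no prescribed indices. Fix a realisation satisfying its conclusion.

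We claim that every realised tile is rainbow. A tile with no old cells has distinct indices from $I'$. Its block lies in $F+Z$, and $(F+Z)^\flat\cap Y_{I'}=0$.

For any other tile there is $\xi$ such that its block lies in $B_\xi+Z$ and its old cells lie in $P_\xi\setminus\{\xi\}$. Give those cells their indices from $I_\xi$. All its indices are then distinct. Since $B_\xi^\flat\cap Y_{I_\xi}=0$, conclusion 2 of Lemma 13 gives
$$(B_\xi+Z)^\flat\cap(Y_{I_\xi}+Y_{I'})=0.$$
This proves the claim. By part 2 and assertion 1 of Lemma 9, $\sum_{\xi\in Q}(\partial P_\xi-\xi)\in H$, as required. ∎

**Lemma 15.** *There is a thin set $X_1$ of tiles contained in $K$ such that $H\subseteq\partial(\mathbb Z^{X_1})+N_1\mathbb Z^K$.*

*Proof.* Fix $i$. Let $\mathcal G\le(\mathbb Z/N_1)^{K_i}$ be generated by the boundaries of the tiles inside $i$. It is generated by the boundaries of some $a$ of them, where $a\le\log_2|\mathcal G|=O(|K_i|)$.

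The group $\operatorname{Isom}(U_i)\times\prod_t\operatorname{Sym}(C_{i,t})$ acts on $\mathcal G$. It is transitive on the tiles inside $i$, and on the cells of $K_i$ at each level.

Let $\mathcal G'\le\mathcal G$ be any subgroup. Every translate $Q_1,\dots,Q_a$ of our generating set generates $\mathcal G/\mathcal G'$. Therefore
$$\sum_{j=1}^a\log_2[\mathcal G'+\mathbb Z\,\partial Q_j:\mathcal G']\ \ge\ \log_2[\mathcal G:\mathcal G'].$$
Average over all translates. Adjoining one uniformly random tile thus reduces the expected logarithmic index to at most $(1-1/a)\log_2[\mathcal G:\mathcal G']$.

After $n^2|K_i|$ independent samples, the expected logarithmic index is $O(|K_i|)\exp(-\Omega(n^2))=o(1)$. So the sample generates $\mathcal G$ with high probability.

The set $K_i$ has $\Theta((\nu/z)^k)$ cells at every level. Hence each of its cells lies in $\Theta(n^2)$ sampled tiles in expectation. By Chernoff's inequality, with high probability all these numbers are $O(n^2)$.

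Fix a sample with both properties for each $i$, and let $X_1$ be their union. By (P1), $\|\partial X_1\|=O(n^4)$. Since $K$ is thin, so is $X_1$. ∎

**Proposition 16.** *Fix $\alpha\in(0,\frac12)$, and let $R$ be an $O(\nu^{-\alpha})$-bounded set of cells. There are a thin set $X$ of tiles and a positive integer $M\le n^{O(1)}$ such that every set $L\subseteq R$ with $L\in\Lambda$ equals $\partial\Phi$ for some $\Phi\in\mathbb Z^X$ with $\|\Phi\|\le M$.*

*Proof.* Use Lemma 14(1) and Lemma 7, with $\beta=\nu^{o(1)}$, to choose for each $\xi\in R$ a tile $P_\xi\ni\xi$ that is rainbow off $\xi$, with the sets $P_\xi\setminus\{\xi\}$ pairwise disjoint. These tiles form a thin set $X_0$. Take $X_1$ from Lemma 15, and $X_2$ from Lemma 10 applied to $K$. Put $X=X_0\cup X_1\cup X_2$.

Given $L$, put $L'=L-\sum_{\xi\in L}\partial P_\xi$. Then $\|L'\|\le1$. Also $L'\in H$ by Lemma 14(3), on choosing any suitable $P_\xi$ for $\xi\notin R$. By Lemma 15,
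$$L'=\partial\Phi_1+N_1J$$
with $\Phi_1\in\{0,\dots,N_1-1\}^{X_1}$ and $J\in\mathbb Z^K$. This equation shows that $J\in\Lambda_{\mathbb R}$ and $\|J\|\le n^{O(1)}$. Lemma 10 expresses $N_1J$ using $X_2$, with coefficients at most $n^{O(1)}$. ∎

## 8. The absorber

**Proposition 17.** *Let $R$ be as in Proposition 16. There is a thin set $A$ of cells, disjoint from $R$, such that $A\cup L$ is a disjoint union of tiles for every $L\subseteq R$ with $L\in\Lambda$.*

*Proof.* Take $X$ and $M$ from Proposition 16, and put $s=M\,\partial X$. This multiset is thin.

By Lemma 7, choose $s(\xi)$ tiles through each cell $\xi$, called the *petals at $\xi$*. We choose them so that all the sets $P\setminus\{\xi\}$, where $P$ is a petal at $\xi$, are pairwise disjoint and avoid $R$. Their union $A_0$ is thin.

Consider every flower whose centre $Q$ is in $X$ and which uses, for each $\xi\in Q$, one of the petals at $\xi$. Each cell lies in at most $n^{O(1)}$ tiles of $X$ and has at most $n^{O(1)}$ petals. So each centre and each petal occurs in at most $n^{O(1)}$ flowers.

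Make each flower a task. Its anchors are the cells of its centre and petals, and its listed cells are those of $\mathcal T^-$ from Lemma 9. A pair of positive gap that is $\preceq$ a tile is $\preceq$ one of that tile's cells. So this is a valid task, by assertions 2 and 3 of Lemma 9. The anchors of all these tasks form a thin multiset.

By Lemma 7, realise the tasks so that all the tiles of all the families $\mathcal T^-$ are pairwise disjoint and avoid $R\cup A_0$. Their union $A_1$ is thin. Put $A=A_0\cup A_1$.

Given $L$, take $\Phi$ from Proposition 16. Then
$$\Psi=M\cdot\mathbf 1_X-\Phi\ge0,\qquad \partial\Psi=s-L.$$
For each $\xi\in L$, set aside one petal at $\xi$. Exactly $\partial\Psi(\xi)$ petals now remain at every cell $\xi$. Take $\Psi(Q)$ copies of each $Q\in X$, and distribute the remaining petals so that each copy receives one petal at each of its cells. This gives distinct flowers, which we call *active*.

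Take the petals set aside, the realised family $\mathcal T^+$ of each active flower, and the realised family $\mathcal T^-$ of every other flower. By assertion 1 of Lemma 9, their total boundary is $L+A_0+A_1$. This is the indicator vector of $A\cup L$, so these tiles partition that set. ∎

## 9. Proof of Theorem 1

Recall that every tile has $r$ cells. Put $\varepsilon=1/(100r^2)$, $\alpha=\varepsilon/(8r)$ and $\eta=\nu^{-\alpha}$.

**Reserve.** Let $R_0$ contain each cell independently with probability $\eta$. By Chernoff's inequality, $R_0$ is $2\eta$-bounded with high probability.

For a fixed cell $\xi$, count the tiles through $\xi$ whose other cells all lie in $R_0$. The mean is $\Theta(\eta^{r-1}\nu^{k-1})$. Changing the status of one cell changes the count by $O(\nu^{k-2})$, and these maximum changes sum to $O(\nu^{k-1})$. By McDiarmid's inequality, the count falls below half its mean with probability at most $\exp(-\Omega(\eta^{2r}\nu))$.

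We may therefore fix a $2\eta$-bounded $R_0$ such that, for every cell $\xi$,
$$\Pr\big(Q\setminus\{\xi\}\subseteq R_0\big)\ge\eta^r\quad\text{for a uniformly random tile }Q\ni\xi.\tag{3}$$
By Lemma 7, with $D=R_0$, choose pairwise disjoint tiles, one through each cell of $R_0$. Their union $R\supseteq R_0$ is $O(\eta)$-bounded and belongs to $\Lambda$.

**Absorber.** Take $A$ from Proposition 17. The case $L=\varnothing$ shows that $A\in\Lambda$. Put $\mu=\tau-A-R\ge0$. Lemma 11 gives $\Phi_*\ge0$ with $\partial\Phi_*=\mu$ and $\|\Phi_*\|=O(\nu^{1-k})$.

**Nibble.** Form a random $r$-uniform hypergraph whose vertices are $\mu(\xi)$ copies of each cell $\xi$. Select each tile $Q$ independently with probability $\nu^{1/2}\Phi_*(Q)=o(1)$. For each selected tile, add an edge consisting of a uniformly random copy of each of its cells.

Every expected degree is $\nu^{1/2}$, and every expected codegree is $O(\nu^{-1/2})$. By Chernoff's inequality, we may fix an outcome with all degrees $\nu^{1/2}\pm\nu^{1/3}$ and all codegrees at most $\nu^{1/4}$.

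For each star $\Sigma$, let $\omega_\Sigma$ count the vertices of an edge that are copies of cells in $\Sigma$. Then $\|\omega_\Sigma\|\le r$, and the total weight is
$$(\nu^{1/2}\pm\nu^{1/3})\sum_{\xi\in\Sigma}\mu(\xi)=\Omega(\nu^{3/2}).$$
Apply (Q2) with $\Delta=\nu^{1/2}+\nu^{1/3}$. In every star, the resulting matching covers all but a proportion $O(\nu^{-\varepsilon/2})$ of the vertices. Its tiles form a set $\mathcal M_1$ for which
$$J=\mu-\partial\mathcal M_1$$
is nonnegative and $O(\nu^{-\varepsilon/2})$-bounded.

**Cover.** For each of the $J(\xi)$ copies of each cell $\xi$, make a task with anchor $\xi$ that lists the new cells of $G_\xi$. Its required event is that their images lie in $R_0$. By (3) we may take $\beta=\eta^{-r}$, and
$$\beta^2\nu^{-\varepsilon/2}=\nu^{-\varepsilon/4}=o(1).$$
Lemma 7 gives a family $\mathcal M_2$ of tiles with $\partial\mathcal M_2=J+R'$ for some set $R'\subseteq R_0$.

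**Absorb.** Put $L=R\setminus R'$. Then
$$\tau-\partial\mathcal M_1-\partial\mathcal M_2=A+L.$$
We have $\tau\in\Lambda$ by Proposition 5, and $A\in\Lambda$. Hence $L\in\Lambda$. By Proposition 17, some family $\mathcal M_3$ of tiles partitions $A\cup L$.

Thus $\mathcal M_1+\mathcal M_2+\mathcal M_3$ is a nonnegative integer weighting with boundary $\tau$. By Section 2, this proves Theorem 1. ∎
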